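\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{\rm\bf Theorem}[section]
\newtheorem{proposition}[theorem]{\rm\bf Proposition}
\newtheorem{lemma}[theorem]{\rm\bf Lemma}
\newtheorem{corollary}[theorem]{\rm\bf Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{\rm\bf Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{\rm\bf Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}^3}
\newcommand{\K}{\mathcal{K}}
\newcommand{\e}{\varepsilon}
\newcommand{\m}{\mathbf{m}}
\DeclareMathOperator{\disp}{disp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\area}{area}

\title[Quasi-Fuchsian surfaces with cusps]{On quasi-Fuchsian surfaces with cusps in hyperbolic 3-manifolds of finite volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

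\begin{document}

\begin{abstract}
We prove that every quasi-Fuchsian group with cusps has a subgroup of finite index which is conjugate, by a $(1+\e)$-quasiconformal map, into the fundamental group of any given non-compact hyperbolic 3-manifold of finite volume. The slopes of the cusps can be prescribed. In particular, such a manifold contains nearly Fuchsian surfaces with cusps, all of whose cusps have one given slope. The surfaces are glued from ideal triangles, and the dilatation is controlled by a supremum norm on complex lambda lengths.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Throughout, $M=\Gamma\backslash\HH$ is an oriented hyperbolic 3-manifold which has finite volume and is not compact. A {\it slope} of $M$ is a conjugacy class of maximal cyclic parabolic subgroups of $\Gamma$; equivalently, it is an isotopy class of essential simple closed curves on a cusp torus. A {\it quasi-Fuchsian group with cusps} is a subgroup of $\mathrm{PSL}_2(\C)$ which is conjugate, by a quasiconformal homeomorphism of the sphere, to the Fuchsian group of a non-compact hyperbolic surface of finite area. It is {\it $K$-quasi-Fuchsian} if the homeomorphism can be taken to be $K$-quasiconformal.

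Kahn and Markovic \cite{KM2} showed that a closed hyperbolic 3-manifold contains $K$-quasi-Fuchsian surfaces for every $K>1$, and Kahn and Wright \cite{KW} extended this to the manifolds $M$ considered here. In both cases the surfaces are closed. This leaves the question of whether $M$ contains nearly Fuchsian surfaces {\it with cusps}. We answer it affirmatively. In fact the geometry of the surface can be prescribed up to a finite cover and a small error, and its slopes can be prescribed exactly.

\medskip
\noindent{\bf Theorem \ref{th:main}.} {\it Let $\Delta$ be a quasi-Fuchsian group with cusps, and assign a slope of $M$ to each cusp of $\Delta$. For every $K>1$ there are a subgroup $\Delta'\subset\Delta$ of finite index and a $K$-quasiconformal homeomorphism $f$ of the sphere such that
\begin{enumerate}
\item $f\Delta'f^{-1}\subset\Gamma$;
\item for every parabolic $\gamma\in\Delta'$, the element $f\gamma f^{-1}$ has the slope assigned to the cusp of $\gamma$.
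\end{enumerate}
Moreover, $f$ can be chosen arbitrarily close to the identity.}
\medskip

The case where $\Delta$ is Fuchsian reads as follows.

\medskip
\noindent{\bf Corollary \ref{cor:fuchsian}.} {\it Let $\alpha$ be a slope of $M$ and let $K>1$. Then $\Gamma$ contains $K$-quasi-Fuchsian groups with cusps all of whose cusps have slope $\alpha$. Their limit sets approximate every round circle, and they can be modelled on finite covers of any given non-compact hyperbolic surface of finite area.}
\medskip

We also deduce that the Hausdorff dimensions of the limit sets of the quasi-Fuchsian subgroups with cusps of slope $\alpha$ are dense in $[1,2]$.

Let us compare these statements with earlier work. Closed quasi-Fuchsian surfaces in cusped manifolds were found by Masters and Zhang \cite{MZ} and by Baker and Cooper \cite{BC}, and they were recently counted by Han, Rao and Wan \cite{HRW}. Cooper and Futer \cite{CF} proved that quasi-Fuchsian surfaces, closed or with cusps, are ubiquitous in $M$; their theorem does not give constants $K$ close to $1$. Maher \cite{Maher} realized all slopes by essential immersed surfaces in hyperbolic punctured torus bundles and two-bridge knot complements. The closest results to Theorem \ref{th:main} that we know are those of Bowen \cite{Bowen}, where $\Delta$ is a convex cocompact free group, and of Rao \cite{Rao}, where $\Delta$ is a closed quasi-Fuchsian group of genus two and $\Gamma$ is cocompact. Our group $\Delta$ is also free. The difficulty is that the peripheral elements of $\Delta'$, which are long words, have to remain exactly parabolic.

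We start from an idea of Alessandrini, Liu, Papadopoulos, Su and Sun \cite{ALPSS}. They showed that, for a surface glued from infinitely many pairs of pants with bounded cuffs, the supremum norm of a change of Fenchel-Nielsen coordinates controls the quasiconformal distance. Such an estimate does not see the number of pieces, so it holds in all covers at once. We prove an estimate of this kind in which the pieces are ideal triangles and the coordinates are logarithms of complex lambda lengths. (For real lambda lengths, a related result is due to Penner and Sullivan \cite{Penner2}.) It is then enough to find in $M$ finitely many triangles of nearly the right shapes whose sides can be paired exactly.

Immersed ideal triangles were used by Kahn and Markovic \cite{KM1} to construct covers of punctured surfaces. The plan of balancing the pieces approximately, by equidistribution, and then making a small homological correction is also theirs \cite{KM3}, and so is the use of both orientations to cancel a homology class \cite{KM2}. Our correction averages over random cones, in the manner of Gromov \cite{Gromov}. We do not use the results of these papers.

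The paper is organized as follows. Section \ref{s:prelim} collects facts on horospheres. In Section \ref{s:qc} we introduce the coordinates and prove the quasiconformal estimate. In Section \ref{s:complex} we show that, in the complex of all triangles of nearly the right shape, small cycles have small fillings. In Section \ref{s:cusp} we construct a positive chain with small boundary; this is where the cusps of $M$ are dealt with. In Section \ref{s:correction} we correct it to a cycle. In Section \ref{s:gluing} we glue the surface and prove Theorem \ref{th:main}. Section \ref{s:examples} contains examples which indicate the limits of the statement.

\section{Preliminaries on hyperbolic geometry}\label{s:prelim}

We use the upper half-space model, with base point $o=(0,1)$. We set $G=\mathrm{PSL}_2(\C)$ and $n_s=\left(\begin{smallmatrix}1&s\\0&1\end{smallmatrix}\right)$. If $g\in G$ has bottom row $(y,y')$, then the last coordinate of $go$ is
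\begin{equation}\label{eq:height}
(|y|^2+|y'|^2)^{-1}.
\end{equation}

Let $V=(\C^2\setminus\{0\})/\pm1$, with Lebesgue measure $du$. For $u=\pm(x,y)\in V$ we write $y=y(u)$, and we call $\xi(u)=x/y$ the {\it centre} of $u$. The elements of $G$ with first column $u$ form a coset $\{gn_s\}$. The points $gn_so$ form a horosphere $H(u)$ centred at $\xi(u)$, on which $s$ is an isometric Euclidean coordinate, well defined up to an additive constant. The measure $dg=du\,ds$ is a Haar measure; here and below, the differential of a complex variable denotes area. A parabolic element fixing $\xi(u)$ fixes $u$ and acts on $H(u)$ by a translation $s\mapsto s+\tau$. On $H(ru)$, $r\in\C^*$, it acts by translation by $\tau/r^2$.

The number $\det(u,v)$, defined up to sign, is the complex version of Penner's lambda length \cite{Penner1}; see \cite{Mathews}. If it is not zero, we denote by $g(u,v)\in G$ the matrix with columns $u$ and $v/\det(u,v)$, and we set
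\[p(u,v)=g(u,v)o\in H(u).\]

\begin{lemma}\label{lem:formulae}
Suppose that $\lambda=\det(u,v)$, $\lambda'=\det(v,w)$ and $\lambda''=\det(w,u)$ are not zero. Then:
\begin{enumerate}
\item $\lambda w+\lambda'u+\lambda''v=0$;
\item $g(u,w)=g(u,v)n_h$, where $h=\lambda'/(\lambda\lambda'')$;
\item for fixed $u$ we have $dv=|\lambda|^2ds\,d\lambda$, where $s$ is the coordinate of $p(u,v)$, and for fixed $u,v$ we have $dw=|\lambda|^{-2}d\lambda'd\lambda''$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may take $u=(1,0)$. Then $v=\lambda(s,1)$ and $w=-\lambda''(s+h,1)$, so $\lambda'=\lambda\lambda''h$. The three formulae follow.
\end{proof}

We call $h$ the {\it displacement} of the corner of $(u,v,w)$ at $u$.

\begin{lemma}[Shimizu \cite{Shimizu}]\label{lem:shimizu}
Let $u,v$ have distinct centres. If a discrete group contains parabolic elements translating $H(u)$ by $\tau$ and $H(v)$ by $\tau'$, then $|\det(u,v)|^2|\tau\tau'|\geq1$.
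\end{lemma}

We fix a $\Gamma$-invariant family of open horoballs with disjoint closures, one at each parabolic fixed point. The {\it height} of a point is $1$ outside these horoballs, and $e^d$ at depth $d$ in one of them. Closed sets of bounded height are compact modulo $\Gamma$. Coordinates are {\it adapted} to a horoball $B$ of the family if $B$ is the set where the last coordinate exceeds $1$. The stabilizer $\Gamma_B$ is then a lattice of translations. If $y=y(u)\neq0$, we let $g_u\in G$ be the element with first column $u$ and bottom row $(y,0)$. The bottom row of $g_un_s$ is $(y,sy)$, so the height on $H(u)\cap B$ is
\begin{equation}\label{eq:disc}
|y|^{-2}(1+|s|^2)^{-1}.
\end{equation}

Weak convergence of measures refers to continuous test functions with compact support. We shall use the equidistribution of expanding closed horospheres in $\Gamma\backslash G$, which is a consequence of mixing (see \cite{EM}). It says that if $q\in V$ is centred at a parabolic fixed point and $\psi\in C_c(\Gamma\backslash G)$, then the mean $\bar\psi(w)$ of $\psi$ over the torus $\{\Gamma g\mid g^{-1}q=w\}$ tends to the mean of $\psi$ as $|w|\to\infty$.

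\begin{lemma}\label{lem:count}
Let $q\in V$ be centred at a parabolic fixed point of $\Gamma$.
\begin{enumerate}
\item As $t\to0^+$, the measure $t^4\sum_{v\in\Gamma q}\delta_{tv}$ converges weakly to $\kappa(q)\,du$, for some $\kappa(q)>0$.
\item In coordinates adapted to $B$, the number of $\Gamma_B$-orbits of $v\in\Gamma q$ with $0<|y(v)|\leq R$ is at most $CR^4$, for all $R>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $F\in C_c(V)$ put $F_t(g)=t^4\sum_{v\in\Gamma q}F(tg^{-1}v)$. By unfolding, $\int F_t\psi$ is a fixed multiple of $\int F(u)\bar\psi(u/t)\,du$. It therefore tends to $\kappa(q)\int F\int\psi$. To obtain the limit of $F_t(1)$, concentrate $\psi$ near the identity and replace $F$ by the supremum and the infimum of its small translates. This proves (1).

By Lemma \ref{lem:shimizu}, the non-zero values of $|y(v)|$ are bounded below, and the centres of the vectors counted in (2) are at mutual distance at least a constant times $R^{-2}$. Comparing areas in $\C/\Gamma_B$ gives (2).
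\end{proof}

\section{Lambda lengths and quasiconformal mappings}\label{s:qc}

We fix a quasi-Fuchsian group with cusps $\Delta=\pi_1(S)$, and we let $\bar S$ be the closed surface obtained by filling in the punctures. We are free to pass to finite covers of $S$, so we may assume that $\bar S$ has a {\it simplicial} triangulation $\Sigma$ whose vertices are the punctures. Indeed, pass to a cover of positive genus, and take a geodesic triangulation with these vertices for a flat or hyperbolic metric on $\bar S$. It becomes simplicial in a finite cover of $\bar S$ of large injectivity radius.

Let $\tilde\Sigma$ be the induced ideal triangulation of the universal cover of $S$. Its vertices correspond to the parabolic fixed points of $\Delta$. Choose equivariantly, for each vertex $a$, a vector $u^0_a\in V$ centred at the corresponding point. We call this family the {\it model}.

Triangles are always oriented like $S$. A {\it full turn} at $a$ is a sequence of consecutive corners at $a$ whose number is the valence of the image of $a$ in $\Sigma$. In the model, the sum of the displacements over a full turn is the translation by which a generator of the stabilizer of $a$ acts on $H(u_a^0)$. We rescale the vectors so that all these sums equal $1$. By Lemma \ref{lem:shimizu}, $|\det(u_a^0,u_b^0)|\geq1$ for $a\neq b$. This means that the open horoballs bounded by the $H(u_a^0)$ are disjoint.

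\begin{definition}
For $0<\e\leq1$, the simplicial complex $\K_\e$ has as vertices the elements of $V$ labelled by a vertex of $\Sigma$, called their {\it type}. Two or three vertices $u_j$ span a simplex if their types span a simplex of $\Sigma$ and if, for a lift $(a_j)$ of that simplex and suitable representatives in $\C^2$,
\[\det(u_j,u_l)=e^{\theta_{jl}}\det(u^0_{a_j},u^0_{a_l}),\qquad|\theta_{jl}|<\e\quad(j\neq l).\]
The complex number $\theta_{jl}$ is the {\it coordinate} of the edge $[u_j,u_l]$.
\end{definition}

The simplices of a given type form an open subset of $V$, $V^2$ or $V^3$, and compactness will refer to this topology. The group $G$ acts simply transitively on the edges of given type and coordinate. Each edge lies on triangles of two types, which induce opposite orientations on it. By Lemma \ref{lem:formulae}, there is exactly one triangle of each type for any values of the two other coordinates. The displacement of a corner is
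\begin{equation}\label{eq:h}
h=h^0e^{\theta'-\theta-\theta''},
\end{equation}
where $h^0$ is its value in the model and $\theta'$ is the coordinate of the opposite side.

A {\it configuration} is a type-preserving simplicial map $a\mapsto u_a$ from $\tilde\Sigma$ to $\K_1$. The dual graph of $\tilde\Sigma$ is a tree. Hence every function $\theta$ on the edges, with $|\theta|<1$, is the system of coordinates of a configuration, unique up to $G$. Once $g(u_a,u_b)$ is fixed for one edge, the configuration depends holomorphically on $\theta$.

\begin{lemma}\label{lem:distinct}
There is $\e_0\in(0,1)$ such that in every configuration with $\|\theta\|_\infty<\e_0$ the centres $\xi(u_a)$ are pairwise distinct.
\end{lemma}

\begin{proof}
For an oriented edge $e=ab$, write $g_e=g(u^0_a,u^0_b)$ and $p_e=g_eo$. The group $\Delta$ is geometrically finite. So there is $C$ such that each point of the convex hull of its limit set outside the open model horoballs is within $C$ of some $p_e$. If the point is on $H(u_a^0)$, we can take $e$ to start at $a$.

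Let $a\neq b$, and let $\Theta$ be the part of the geodesic from $\xi(u^0_a)$ to $\xi(u_b^0)$ outside the open model horoballs. It is compact and non-empty. Take a maximal $L$-separated subset $x_0,\dots,x_m$ of $\Theta$, in its natural order, and edges $e_j$ with $d(p_{e_j},x_j)\leq C$. Consider the broken geodesic with vertices
\[\xi(u_a^0),\ p_{e_0},\dots,\ p_{e_m},\ \xi(u_b^0).\]
Its finite sides have length at least $L-2C$. For large $L$ its angles are at least some $\beta>0$ depending only on $C$. We fix $L$ so large that every broken geodesic with angles at least $\beta/2$ and sides at least $L-2C-1$ is a quasi-geodesic, and so has distinct endpoints.

Either $d(x_j,x_{j+1})\leq2L$, or the segment $[x_j,x_{j+1}]$ lies in a single horoball apart from two end pieces of length at most $L$. In both cases there are edges $e,e'$ starting at a common vertex such that $d(p_{e_j},p_e)$ and $d(p_{e'},p_{e_{j+1}})$ are at most $2L+2C$. Thus
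\[g_{e_j}^{-1}g_{e_{j+1}}=A_1n_sA_2,\qquad A_1=g_{e_j}^{-1}g_e,\quad A_2=g_{e'}^{-1}g_{e_{j+1}}.\]
The pairs of edges which define $A_1$ and $A_2$ lie in finitely many $\Delta$-orbits. The number $s$ is, up to sign, a sum of $O(1+|s|)$ consecutive displacements, because each full turn contributes $1$.

Denote by primes the corresponding quantities in the given configuration. Then $A'_1,A_2'$ are $O(\e_0)$-close to $A_1,A_2$, and $|s'-s|=O(\e_0)(1+|s|)$ by (\ref{eq:h}). As $s\to\infty$, both $A_1n_sA_2o$ and $A_1'n_{s'}A_2'o$ approach the boundary, at $A_1\infty$ and $A_1'\infty$ respectively. Hence, for small $\e_0$, these two points are close in the compactification of $\HH$, uniformly in $s$. The same holds for the inverse matrices. Finally, $g_{e_0}^{-1}\xi(u_a^0)=A_1\infty$ for a matrix $A_1$ of the same kind, and likewise at $b$.

So, for $\e_0$ small and independent of $a,b$, the corresponding broken geodesic of the configuration has angles at least $\beta/2$ and sides at least $L-2C-1$. Its endpoints are $\xi(u_a)$ and $\xi(u_b)$.
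\end{proof}

We recall the equivariant form of S\l odkowski's extension theorem. The bound on the dilatation is due to Bers and Royden \cite{BR}.

\begin{theorem}[Earle, Kra and Krushkal' \cite{EKK}]\label{th:EKK}
Let $f_\tau$, $|\tau|<1$, be a holomorphic motion of a set with at least three points which is invariant under a group $\Delta'$ of M\"obius transformations. Suppose that each $f_\tau$ conjugates each element of $\Delta'$ to a M\"obius transformation. Then the motion extends to a holomorphic motion of the sphere with the same property, and the extension of $f_\tau$ has dilatation at most $(1+|\tau|)/(1-|\tau|)$.
\end{theorem}

The next statement is our counterpart of the estimate of \cite{ALPSS}. The constant does not depend on $\Delta'$.

\begin{proposition}\label{prop:qc}
Let $(u_a)$ be a configuration with $\|\theta\|_\infty\leq\e<\e_0$, where $\theta$ is invariant under a subgroup $\Delta'\subset\Delta$. Define $\rho:\Delta'\to G$ by $u_{\gamma a}=\rho(\gamma)u_a$. Then there is a quasiconformal map $f$ of the sphere such that
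\[f(\xi(u_a^0))=\xi(u_a),\qquad f\gamma f^{-1}=\rho(\gamma),\qquad K(f)\leq\frac{\e_0+\e}{\e_0-\e}.\]
\end{proposition}

\begin{proof}
Consider the configurations with coordinates $\tau\e_0\theta/\e$, $|\tau|<1$, normalized like the model on one edge. By Lemma \ref{lem:distinct} their centres define a holomorphic motion. It is equivariant, since coordinates determine a configuration up to $G$. Apply Theorem \ref{th:EKK} at $\tau=\e/\e_0$ and compose with an element of $G$.
\end{proof}

We decrease $\e_0$ so that in $\K_{\e_0}$ the displacements over a full turn always add up to a number within $1/2$ of $1$. We fix $D\geq1$ such that $D^{-1}\leq|\det(u,v)|\leq D$ for all edges and $|h|\leq D$ for all corners of $\K_{\e_0}$. Until the proof of Theorem \ref{th:main}, a positive number $\e<\e_0/3$ is fixed.

\section{The complex of triangles}\label{s:complex}

For each vertex $k$ of $\Sigma$, let $\alpha_k\in\Gamma$ generate a subgroup in the slope assigned to $k$. Choose $q_k\in V$ such that $\alpha_k$ translates $H(q_k)$ by $1$. For $t>0$, let $\mu_t$ be the measure giving mass $t^4/(2\kappa(q_k))$ to each vertex of type $k$ in
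\[t\,\Gamma q_k\ \cup\ it\,\Gamma q_k.\]
We call these vertices the {\it atoms}. The two orbits are distinct, since $\Gamma$ is torsion-free. The element $\alpha_k$ translates $H(tq_k)$ by $t^{-2}$ and $H(itq_k)$ by $-t^{-2}$. Thus an element of the stabilizer $\Gamma_u$ of an atom $u$ has the assigned slope if it translates $H(u)$ by a non-zero real number.

By Lemma \ref{lem:count}, $\mu_t$ converges weakly to Lebesgue measure on the vertices of each type. For small $t$, which we always assume, the horosphere of an atom does not meet the horoball of our family with the same centre. For a simplex $\sigma$ we write $\mu_t(\sigma)$ for the product of the masses of its vertices.

Choose a continuous radial probability density $\phi$ on $\C$ which is positive exactly on $|\theta|<\e$. For a triangle of $\K_\e$ set
\[\Phi(u,v,w)=\frac{\phi(\theta)\phi(\theta')\phi(\theta'')}{|\lambda\lambda'\lambda''|^2},\]
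and set $\Phi=0$ on all other triples. This function is bounded, continuous and $G$-invariant.

\begin{lemma}\label{lem:balance}
\begin{enumerate}
\item For each edge $[u,v]$, the integral $\int\Phi(u,v,w)\,dw$ is the same for the two types of $w$.
\item Fix $u$ and a type of triangle at $u$. Then
\[\Phi\,dv\,dw=\phi(\theta)\phi(\theta')\phi(\theta'')\,ds\,d\theta\,d\theta'd\theta''.\]
For this measure, both $p(u,v)$ and $p(u,w)$ are distributed by area on $H(u)$, and the mean displacement is $h^0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Use Lemma \ref{lem:formulae}(3) and $d\lambda=|\lambda|^2d\theta$. The integral in (1) is $\phi(\theta)|\lambda|^{-4}$. The last assertion follows from (\ref{eq:h}) and the mean value property.
\end{proof}

All chains have real coefficients. Taking types defines a simplicial map $\K_\e\to\Sigma$.

\begin{lemma}\label{lem:topology}
\begin{enumerate}
\item The link of each vertex of $\K_\e$ is connected.
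\item For every $R$, the subcomplex spanned by the vertices of norm greater than $R$ is connected, contains a neighbour of every vertex, and its first homology maps onto $H_1(\Sigma)$.
\item The map $H_1(\K_\e)\to H_1(\Sigma)$ is injective.
\end{enumerate}
\end{lemma}

\begin{proof}
The neighbours of $u$ of a given type are parametrized by $(s,\theta)$, so they form a connected and unbounded set. By openness, two nearby ones have a common neighbour in the link. Consecutive types are adjacent in the link, and (1) follows.

In the same way, two nearby vertices of type $k$ have a common neighbour of any given adjacent type $k'$ and of norm greater than $R$. The set $\{|u|>R\}$ is connected. So any two of its vertices of type $k$ are joined in the subcomplex by a path whose types alternate between $k$ and $k'$. Every path of $\Sigma$ lifts to the subcomplex, and this gives (2).

For (3), it suffices to show that every 1-cocycle $\omega$ on $\K_\e$ is cohomologous to the pull-back of a cocycle on $\Sigma$. The edges of a given type $e=kk'$ form a space $E_e$ homeomorphic to the product of $G$ and a disc. All the edges near a given one form a triangle with one and the same vertex. So locally $\omega(u,v)=F'(v)-F(u)$, and the pair $(F,F')$ is unique up to adding a common constant. The group $\pi_1(E_e)$ is finite, so these local solutions have no monodromy. The fibres of both projections $E_e\to V$ are connected. We thus get functions on $V$ such that
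\[\omega(u,v)=F_{e,k'}(v)-F_{e,k}(u)\quad\text{on }E_e.\]

On the triangles of a given type, the cocycle condition now says that a function of $u$, a function of $v$ and a function of $w$ add up to zero. The first one is $F_{e',k}-F_{e,k}$, where $e,e'$ are the two sides at $k$. These triangles form an open set which projects onto $V$, so this function is locally constant, hence constant. Therefore all the functions $F_{e,k}$ at $k$ agree up to constants. After subtracting a coboundary, $\omega$ depends only on types.
\end{proof}

\begin{definition}
Let $t_n\to0$. A sequence of chains $z_n$ is {\it negligible in $\K_\e$} if they are supported in one compact set of simplices of $\K_\e$, and $|z_n(\sigma)|\leq\delta_n\mu_{t_n}(\sigma)$ for all $\sigma$, where $\delta_n\to0$.
\end{definition}

We shall omit the index $n$, write $\mu$ for $\mu_{t_n}$, and discard finitely many terms when needed. The boundary of a negligible chain is negligible, since the $\mu$-measure of a compact set stays bounded.

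\begin{proposition}\label{prop:fill}
Let $z$ be negligible in $\K_\e$. Suppose that $z$ is a 0-chain of total mass zero, or a 1-cycle whose image in $H_1(\Sigma)$ is zero. Then $z$ is the boundary of a chain which is negligible in $\K_\e$.
\end{proposition}

\begin{proof}
Let $\mathcal C$ be a compact set of simplices supporting $z$, and let $\mathcal C_0$ be the set of their vertices. By Lemma \ref{lem:topology}(2), we can choose outside $\mathcal C_0$ a base vertex, and cycles $\sigma_1,\dots,\sigma_m$ which map to a basis of $H_1(\Sigma)$. Each $u\in\mathcal C_0$ is the end of a path from the base vertex whose other vertices are outside $\mathcal C_0$. The same path, with its last vertex moved, serves for a compact neighbourhood of $u$. Cover $\mathcal C_0$ by finitely many such neighbourhoods $A_j$, with paths $P_j(u)$. For each $u$ select one of these paths and call it $P(u)$.

Suppose that $z$ is a 1-cycle. For $[u,v]\in\mathcal C\cap(A_j\times A_l)$, Lemma \ref{lem:topology}(3) gives a 2-chain $d$ such that
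\begin{equation}\label{eq:cone}
P_j(u)+[u,v]-P_l(v)=\partial d+\sum_r m_r\sigma_r.
\end{equation}
The vertices $u,v$ occur neither in the $\sigma_r$ nor elsewhere in the paths. So (\ref{eq:cone}) persists when $u$ and $v$ are moved in small compact neighbourhoods, wherever they occur. By compactness, finitely many chains $d$, with $u,v$ allowed to move, provide a chain $d(u,v)$ for every edge of $\mathcal C$ and the selected paths.

Call {\it auxiliary} the finitely many vertices which are kept fixed in the paths, in the $\sigma_r$ and in the chains $d$. Choose a closed ball around each of them, so small that all our simplices stay in a compact set of simplices of $\K_\e$ when the auxiliary vertices move in these balls. Now replace each auxiliary vertex, independently, by a random atom of its ball, with probability proportional to $\mu$. The identities (\ref{eq:cone}) are preserved. Let $b$ be the expectation of
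\[\sum z(u)P(u)\qquad\text{or}\qquad\sum z(u,v)\,d(u,v),\]
according to the degree of $z$. In the first case $\partial b=z$ because the total mass is zero. In the second case the paths cancel because $z$ is a cycle, and the $\sigma_r$ cancel because the image of $z$ in $H_1(\Sigma)$ is zero. Again $\partial b=z$.

To estimate the coefficient of a simplex in $b$, consider one of the finitely many ways in which it can arise. The coefficient of $z$ contributes $\delta_n\mu(u)$ or $\delta_n\mu(u)\mu(v)$. Summing over those of $u,v$ which are not vertices of the simplex gives a bounded factor. Each random vertex takes the required value $w$ with probability at most $C\mu(w)$, since the measures of the balls are bounded below. Hence $b$ is negligible.
\end{proof}

\section{Chains with small boundary}\label{s:cusp}

By Lemma \ref{lem:balance}, the chain $\Phi\mu_t$ has small boundary on compact sets. This is no longer so deep in the cusps of $M$, where the atoms are too sparse. In this section we replace it there by a chain which is exactly balanced.

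Let $\theta$ be a function on the edges of $\Sigma$, distributed by the probability measure $d\nu=\prod_e\phi(\theta_e)\,d\theta_e$. It defines a configuration $u^\theta$ which is equivariant under a group $\Delta_\theta$, and this group is quasi-Fuchsian by Proposition \ref{prop:qc}. A {\it sheet} is a translate $gu^\theta$, regarded as a subcomplex of $\K_\e$. Each edge of a sheet lies on exactly two of its triangles, one of each type. Let $\m$ be the measure $dg\,d\nu(\theta)$ on sheets, with $g\in G/\Delta_\theta$.

Given a type $k$, normalize $u^\theta$ so that $g(u_a^\theta,u_b^\theta)=1$ for a fixed edge $ab$ with $a$ of type $k$. The stabilizer of $a$ is then generated by $n_\ell$, where $\ell=\ell_k(\theta)$ satisfies $|\ell-1|\leq1/2$. For a vertex $u$ of type $k$, and $g$ with first column $u$, let $\m_u$ be the measure $ds\,d\nu(\theta)$ on the sheets $gn_su^\theta$, with $s\in\C/\ell\Z$. By unfolding and Lemma \ref{lem:balance}(2), we have for non-negative functions $F$
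\begin{gather}
\int\sum_{u\in X}F(u,X)\,d\m(X)=\iint F(u,X)\,d\m_u(X)\,du,\label{eq:unfold1}\\
\int\sum_{(u,v,w)\subset X}F(v,w)\,d\m_u(X)=\iint F(v,w)\,\Phi(u,v,w)\,dv\,dw.\label{eq:unfold2}
\end{gather}

Let $\Lambda_\theta\subset\C$ be the limit set of $\Delta_\theta$, with $\infty$ removed. It has area zero and is invariant under translation by $\ell$. It lies within a distance $D_1$ of $\ell\Z$, where $D_1$ does not depend on $\theta$. Indeed, this holds for $\theta=0$, and the maps of Proposition \ref{prop:qc} have bounded dilatation and send $0,1,\infty$ to $0,\ell,\infty$. Also, by Lemma \ref{lem:shimizu}, any two vertices of a sheet satisfy
\begin{equation}\label{eq:separated}
|\det(v,w)|\geq1/2.
\end{equation}

We now use coordinates adapted to a horoball $B$, and we suppose that $y=y(u)\neq0$. If $w'$ is a vertex of $u^\theta$ other than $(1,0)$, then the vertex $w=g_un_sw'$ satisfies
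\begin{equation}\label{eq:yw}
|y(w)|=|y|\,|y(w')|\,|s+\xi(w')|.
\end{equation}
We define the {\it clearance} of the sheet $g_un_su^\theta$ at $u$ to be $|y|\dist(-s,\Lambda_\theta)$. By (\ref{eq:separated}) and (\ref{eq:yw}), if the clearance at $u$ is at least $r$, then all the other vertices of the sheet have $|y(w)|\geq r/2$.

\begin{lemma}\label{lem:clear}
Let $\mathcal C$ be a compact set of triples. The integral for $\m_u$, over the sheets of clearance less than $r$, of the number of triangles at $u$ which belong to $\mathcal C$ tends to zero with $r$, uniformly over all $u$ with $y(u)\neq0$.
\end{lemma}

\begin{proof}
By unfolding, the integral is at most a constant times the measure of the set of pairs $(\theta,s)$, $s\in\C$, such that
\[g_un_s\in\Omega\quad\text{and}\quad\dist(-s,\Lambda_\theta)<r/|y|.\]
Here $\Omega\subset G$ is a compact set depending on $\mathcal C$. For given $u$, the first condition confines $s$ to a set of diameter at most a constant $D_2$. Let $r_1>0$ be small, and let $r<r_1$.

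Suppose that $|y|<r_1$, and fix $s_0$ with $g_un_{s_0}\in\Omega$. The norm of the row $(y,s_0y)$ is bounded below, so $|s_0y|$ is bounded below. The second condition gives $\dist(s_0,\ell\R)\leq D_1+D_2+r/|y|$. So the lines $s_0\R$ and $\ell\R$ make an angle $O(r_1)$. The holomorphic function $\ell_k$ is not constant, since adding $\tau$ to all the coordinates multiplies it by $e^{-\tau}$. Hence the distribution of $\arg\ell_k$ has no point masses. The measure of the possible $\theta$ is thus uniformly small if $r_1$ is small.

Now fix $r_1$ and suppose that $|y|\geq r_1$. Then $-s$ lies in the $r/r_1$-neighbourhood of $\Lambda_\theta$. The set $\Lambda_\theta/\ell\Z$ is compact and has area zero. So the area of this neighbourhood in a disc of radius $D_2$ tends to zero with $r$, uniformly in the disc. We conclude by dominated convergence in $\theta$.
\end{proof}

\begin{lemma}\label{lem:size}
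The integral for $\m_u$, over the sheets of clearance at least $r$, of the number of triangles whose three vertices have $|y|\leq1$ is at most $C(r)|y(u)|^{-2}$.
\end{lemma}

\begin{proof}
We first count the vertices $w\neq u$ with $|y(w)|\leq1$. By (\ref{eq:yw}), they have $|y(w')|\leq1/r$. By (\ref{eq:separated}), the centres of such vectors $w'$ are $r^2/2$-separated, so their number modulo $n_\ell$ is bounded in terms of $r$. After unfolding, each of them contributes at most the area of a disc of radius $2/|y(u)|$.

Such a vertex has $|y(w)|\geq r/2$. If $v$ is a neighbour and $g(w,v)=g_wn_s$, then $|y(v)|\geq|s\,y(w)|/D$. So $|y(v)|\leq1$ forces $|s|\leq2D/r$. The values of $s$ form boundedly many arithmetic progressions, with difference of modulus at least $1/2$. Hence the number of triangles to be counted at $w$ is bounded in terms of $r$.
\end{proof}

\begin{proposition}\label{prop:almost}
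There is $h_1>1$ with the following property. Let $\mathcal C$ be a compact set of triples and let $\delta>0$. For all small $t$ there is a non-negative $\Gamma$-invariant 2-chain $c$ of $\K_{2\e}$, supported on finitely many orbits of triangles whose vertices are atoms, such that
\begin{enumerate}
\item $|c(T)-\Phi(T)\mu_t(T)|\leq\delta\mu_t(T)$ for $T\in\mathcal C$;
\item $\partial c$ vanishes on every edge $[u,v]$ for which $p(u,v)$ has height at least $h_1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $\mu=\mu_t$. Put $r_0=1/(2D)$ and $h_1=(2D^3/r_0)^2$. A triangle of $\K_{2\e}$ is {\it high} at $B$ if its vertices have $|y|\leq r_0$ in adapted coordinates. By (\ref{eq:height}), its points $p(u,v)$ then lie in $B$, so $B$ is unique. Conversely, if $p(u,v)\in B$ has height at least $h_1$, then $|y(u)|,|y(v)|\leq r_0/(2D^2)$. By Lemma \ref{lem:formulae}(1), all the triangles on $[u,v]$ are then high.

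On the triangles which are not high we set $c=\Phi\mu$. They lie in a compact set modulo $\Gamma$, so this involves finitely many orbits. It remains to define $c$ on the high triangles, $\Gamma_B$-invariantly, for one horoball $B$ in each orbit. The triangles of $\mathcal C$ are high at finitely many horoballs only. So, after enlarging $\mathcal C$, it suffices to check (1) at $B$. For small $t$, an atom with $y=0$ has small norm and lies in no high triangle.

\smallskip
\noindent{\it Step 1. Cells.} Write $u=\pm y(\xi,1)$. Given a small $\eta>0$, partition the vertices of each type with $0<|y|\leq1$ into {\it cells}. A cell is the product of a parallelogram in the variable $\xi$, taken from a $\Gamma_B$-invariant grid of mesh at most $\eta$, and of a sector in the variable $y$, of angle at most $\eta$, in an annulus $e^{-(j+1)\eta}<|y|\leq e^{-j\eta}$.

We have $\det(u,u')=yy'(\xi-\xi')$. So moving the vertices of a triangle within their cells changes its coordinates by $O(\eta)$. We take $\eta$ so small that this carries triangles of $\K_\e$ into $\K_{2\e}$. The cells meeting a fixed compact set have Euclidean diameter $O(\eta)$. So we may also assume that the products of three cells meeting $\mathcal C$ lie in a compact set $\mathcal C'$, and that $\Phi$ varies by at most $\delta/4$ on each of them.

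\smallskip
\noindent{\it Step 2. Definition of the chain.} Let $r>0$, and let $r_*<r/4$ be of the form $e^{-j\eta}$. Both will be chosen in Step 3. We use two measures on sheets. The first is $\m$, restricted to the sheets all of whose vertices have $|y|>r_*$. The second is
\[\sum_{0<|y(u)|\leq r_*}\mu(u)\,\m_u\big|_{\{\text{clearance}\,\geq\, r\}}.\]
Let $W_0$ and $W_1$ be the corresponding measures on triangles, obtained by counting the triangles of each sheet and integrating. Put $W=W_0+W_1$.

For an atom $u$ with $0<|y|\leq1$, let $Q_u$ be its cell if $|y|>r_*$, and let $Q_u=\{u\}$ otherwise. The cells with $|y|>r_*$ form finitely many $\Gamma_B$-orbits. So the ratio of $\mu(Q)$ to the volume $|Q|$ tends to $1$ uniformly on these cells as $t\to0$. On high triangles of atoms we set
\begin{equation}\label{eq:c}
c(u,v,w)=\mu(u)\mu(v)\mu(w)\,\frac{W(Q_u\times Q_v\times Q_w)}{\mu(Q_u)\mu(Q_v)\mu(Q_w)}.
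\end{equation}
The right-hand side is finite by (\ref{eq:unfold1}), (\ref{eq:unfold2}) and the bound on $W_1$ below. By Step 1 it vanishes on triples which are not triangles of $\K_{2\e}$. There are finitely many $\Gamma_B$-orbits of atoms with $0<|y|\leq1$, and adjacent ones satisfy $|\xi-\xi'|\leq D/|yy'|$. So the support of $c$ consists of finitely many orbits.

Let $[u,v]$ be as in (2). If a sheet of either measure has an edge in $Q_u\times Q_v$, then the third vertex of each triangle on this edge has $0<|y|\leq1$, and it belongs to one of the sets $Q_w$. Sum (\ref{eq:c}) over the atoms $w$ of one of the two types. The result is $\mu(u)\mu(v)/(\mu(Q_u)\mu(Q_v))$ times the integral of the number of edges in $Q_u\times Q_v$. It does not depend on the type, and (2) follows.

\smallskip
\noindent{\it Step 3. The estimate.} Let $(u,v,w)\in\mathcal C$ be a high triangle of atoms, with $|y(u)|$ minimal. The determinants are bounded below and the norms are bounded above. Hence $|y(v)|$ and $|y(w)|$ exceed a positive constant depending on $\mathcal C$, and we take $r$ smaller than this constant. Then $|Q_v||Q_w|\geq\kappa_0$, where $\kappa_0>0$ depends only on $\mathcal C$ and on the cells. We choose $r$ so that the integral in Lemma \ref{lem:clear}, for $\mathcal C'$, is less than $\kappa_0\delta/4$.

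If $|y(u)|\leq r_*$, only the term of $u$ in $W_1$ contributes. By (\ref{eq:unfold2}),
\[\left|\frac{W(Q_u\times Q_v\times Q_w)}{\mu(u)|Q_v||Q_w|}-\Phi(u,v,w)\right|\leq\frac\delta2.\]

Suppose that $|y(u)|>r_*$. A sheet with clearance at least $r$ at a point of $Q_u$ has all its vertices in $|y|>r_*$. So (\ref{eq:unfold1}) and (\ref{eq:unfold2}) give
\[\left|\frac{W_0(Q_u\times Q_v\times Q_w)}{|Q_u||Q_v||Q_w|}-\Phi(u,v,w)\right|\leq\frac\delta2.\]
The measure $W_1$ charges this product only if $Q_u$ meets $|y|\geq r/2$. In that case $|Q_u|$ has a lower bound independent of $r_*$. By Lemmas \ref{lem:size} and \ref{lem:count}(2), the total mass of $W_1$ in $|y|\leq1$, modulo $\Gamma_B$, is at most
\[C(r)\sum_{\substack{u\bmod\Gamma_B\\0<|y(u)|\leq r_*}}\frac{\mu(u)}{|y(u)|^2}\leq C'(r)\sum_{j\geq0}(2^{-j}r_*)^2\leq2C'(r)r_*^2,\]
uniformly in $t$. We choose $r_*$ so small that $W_1$ adds at most $\delta/4$ to the last quotient. Finally we take $t$ small, and (1) follows from (\ref{eq:c}).
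\end{proof}

\section{Correcting the chain}\label{s:correction}

We apply Proposition \ref{prop:almost} to an exhaustion by compact sets, with $\delta\to0$. This gives a sequence $t_n\to0$ and chains $c$ such that
\begin{equation}\label{eq:close}
c=(\Phi+o(1))\,\mu\quad\text{uniformly on compact sets.}
\end{equation}
Put $z=\partial c$. It is supported in a fixed compact set modulo $\Gamma$. By (\ref{eq:close}), Lemma \ref{lem:balance}(1) and the weak convergence of $\mu$, we have $|z(u,v)|\leq o(1)\mu(u)\mu(v)$, uniformly over all edges.

In order to apply Proposition \ref{prop:fill}, we must write $z$ as the sum of the translates of a negligible cycle. For this we keep track of the horospheres. Let $\hat\K$ be the graph whose vertices are the pairs $(u,p)$ with $p\in H(u)$. It has two kinds of edges:
\begin{itemize}
\item each edge $[u,v]$ of $\K_{3\e}$ joins $(u,p(u,v))$ to $(v,p(v,u))$;
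\item each oriented Euclidean segment $[p,p']$ of $H(u)$, {\it labelled} by $u$, joins $(u,p)$ to $(u,p')$.
\end{itemize}
This graph maps equivariantly to $\HH$. For a 2-chain $b$ we set
\[L_u(b)=\sum_{(u,v,w)}b(u,v,w)\,[p(u,v),p(u,w)],\qquad L(b)=\sum_uL_u(b).\]
For a single triangle $T$, the chain $\partial T-L(T)$ is a closed hexagon in $\hat\K$.

If $u$ is an atom, then $T_u=H(u)/\Gamma_u$ is a torus. For a $\Gamma_u$-invariant chain $J$ of segments in $H(u)$, let $\disp J\in\C$ be the weighted sum of the vectors $p'-p$ over the orbits of segments. If $J$ is a cycle, this is its class in $H_1(T_u;\R)=\C$.

We begin with a lemma on the Euclidean plane. What matters is that the constant does not depend on the radius.

\begin{lemma}\label{lem:circle}
Let $\beta$ be a finite 0-chain in $\C$ of total mass zero, supported within distance $d$ of the circle $|s|=R$, and of absolute weight at most $\delta$ in each unit disc. Then $\beta$ bounds a finite chain of segments of length at most $C$, contained in $R-C\leq|s|\leq2R+C$, such that the segments meeting any unit disc have absolute weight at most $C\delta$. Here $C$ depends only on $d$.
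\end{lemma}

\begin{proof}
Let $m=\lceil R\rceil+3$ and $s_{jl}=(R+j)e^{2\pi il/m}$ for $1\leq j,l\leq m$. Move each mass to the nearest point $s_{1l}$. This gives masses $\beta_l=O(\delta)$ with sum zero. Send $\beta_l/m$ to each point $s_{jl}$, along unit radial segments. On the $j$-th polygon, the resulting masses are the boundary of a combination of the sides, with the partial sums of the $\beta_l/m$ as coefficients. All the weights used are $O(\delta)$, and a unit disc meets a bounded number of the radial segments and sides.
\end{proof}

\begin{lemma}\label{lem:J}
There is a $\Gamma$-equivariant family of chains $J_u$ of segments in $H(u)$, indexed by the atoms, such that
\begin{enumerate}
\item $\partial J_u=\partial L_u(c)$ and $\disp(L_u(c)-J_u)=\mu(u)\area(T_u)$;
\item the segments have uniformly bounded length and height, and those meeting any unit disc have absolute weight $o(1)\mu(u)$, uniformly.
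\end{enumerate}
\end{lemma}

\begin{proof}
Tile the horospheres of the atoms, equivariantly, by parallelograms with diameter in $[1/2,1]$, obtained by subdividing fixed fundamental parallelograms of the cusps. We use the superscript $\#$ for the operation of moving each point to the centre of its tile. Write $L_u=L_u(c)$, and let
\[L_u^0=\mu(u)\iint\Phi(u,v,w)\,[p(u,v),p(u,w)]^\#\,dv\,dw,\]
summed over the types of triangles at $u$. By Lemma \ref{lem:balance}(2), the initial and final points of the segments have the same distribution. So $L^0_u$ is a cycle, and the operation $\#$ does not change the total displacement. As the numbers $h^0$ add up to $1$, we get $\disp L_u^0=\mu(u)\area(T_u)$.

Put $E_u=L_u^\#-L_u^0$. Its segments have length at most $d=D+2$. Below any fixed height, its coefficients are $o(1)\mu(u)$, uniformly. This follows from (\ref{eq:close}) and weak convergence: modulo $\Gamma$, the vertex $u$ and the two tiles vary in a compact family, and the set of $(v,w)$ for which $p(u,v)$ and $p(u,w)$ lie in given tiles has boundary of measure zero.

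We have $\partial L_u=-\sum_vz(u,v)\,p(u,v)$. Let
\[I_u=-\sum_vz(u,v)\,[p(u,v)^\#,p(u,v)].\]
This chain satisfies (2). Moreover $\partial I_u=\partial L_u-\partial L_u^\#$ and $\disp I_u=\disp(L_u-L_u^\#)$. Thus $I_u+E_u$ satisfies (1). It remains to modify $E_u$ at large heights.

Fix a large $h_2>eh_1$. By (\ref{eq:disc}), the points of $H(u)\cap B$ of height greater than $h_2$, if there are any, form a disc $|s|<R$. Let $E_{u,B}$ be the part of $E_u$ made of the segments which start in this disc. The chain $\partial E_u=(\partial L_u)^\#$ vanishes in the disc, by Proposition \ref{prop:almost}(2). Hence $\partial E_{u,B}$ is supported within distance $d$ of the circle. The height is bounded there, so $\partial E_{u,B}$ has weight $o(1)\mu(u)$ in each unit disc.

Replace $E_{u,B}$ by the chain with the same boundary given by Lemma \ref{lem:circle}. This can be done equivariantly, since the pair $(u,B)$ has trivial stabilizer. By (\ref{eq:disc}), the heights on the new chain are comparable to $h_2$, with constants depending only on $d$. So for large $h_2$ it lies in $B$, and the chains for different horoballs do not overlap. We have added finite cycles in the plane, which change neither boundary nor displacement. The resulting chain $J_u$ satisfies (1) and (2).
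\end{proof}

Set $J=\sum_uJ_u$ and $\hat z=z-J$. This is a $\Gamma$-invariant cycle of $\hat\K$, and it defines a class in $H_1(M;\R)$. The hexagons are null-homotopic in $M$, so this class is the sum of the classes of $L_u(c)-J_u$ over the orbits of atoms. By Lemma \ref{lem:J}(1), the orbits of $tq_k$ and $itq_k$ contribute opposite multiples of $[\alpha_k]$. Therefore
\begin{equation}\label{eq:null}
[\hat z]=0\quad\text{in }H_1(M;\R).
\end{equation}

We say that a chain of $\hat\K$ is negligible if it lies over a fixed compact subset of $\HH$, its part in $\K_{3\e}$ is negligible, and the points or segments labelled by each $u$ have absolute weight $o(1)\mu(u)$, uniformly in $u$. A negligible 0-chain of $\hat\K$ of total mass zero bounds a negligible 1-chain whose edges of the first kind are in $\K_\e$. Indeed, forget the points $p$ and apply Proposition \ref{prop:fill}. What is left has mass zero on each label, and it bounds segments.

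\begin{lemma}\label{lem:lift}
There is a negligible cycle $\tilde z-\tilde J$ of $\hat\K$ such that $\sum_\gamma\gamma\tilde z=z$ and $\sum_\gamma\gamma\tilde J=J$. Here $\tilde J$ consists of segments, and $\tilde z$ of edges with $|\theta|\leq2\e$.
\end{lemma}

\begin{proof}
Let $F$ be an exact fundamental set for $\Gamma$ contained in a Dirichlet polyhedron. Orient the edges of $\hat\K$ invariantly, and let $\hat z_0$ be the part of $\hat z$ made of the edges which start over $F$. It is negligible, and its translates add up to $\hat z$.

Write $\partial\hat z_0=\sum\gamma f_\gamma$, where the $f_\gamma$ are negligible 0-chains over $F$ and $\gamma$ runs over a fixed finite set. Since $\hat z$ is a cycle, $\sum f_\gamma=0$. Thus $\partial\hat z_0=\sum(\gamma-1)f_\gamma$. The total masses $m_\gamma$ of the $f_\gamma$ tend to zero, and $\sum m_\gamma[\gamma]=[\hat z]=0$ by (\ref{eq:null}).

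Let $I$ be the augmentation ideal of $\R[\Gamma]$, so that $I/I^2=H_1(M;\R)$. The element $\sum m_\gamma(\gamma-1)$ tends to zero in a fixed finite-dimensional subspace of $I^2$. Hence
\[\sum m_\gamma(\gamma-1)=\sum m_{\gamma,\gamma'}(\gamma-1)(\gamma'-1),\]
with a fixed finite set of pairs and with $m_{\gamma,\gamma'}\to0$. Let $f_*$ be the restriction of $\mu$ to a fixed ball, normalized to have mass one, each atom $u$ being placed at the point of $H(u)$ nearest to $o$. Then $\partial\hat z_0=\sum(\gamma-1)f'_\gamma$, where
\[f'_\gamma=f_\gamma-m_\gamma f_*+\sum_{\gamma'}m_{\gamma,\gamma'}(\gamma'-1)f_*.\]
These chains are negligible and have total mass zero. So $f_\gamma'=\partial e_\gamma$ with $e_\gamma$ negligible. The required cycle is $\hat z_0-\sum(\gamma-1)e_\gamma$.
\end{proof}

\begin{proposition}\label{prop:cycle}
For large $n$ there is a $\Gamma$-invariant 2-cycle $c'\geq c/2$, supported on finitely many orbits of triangles whose vertices are atoms and whose edges have $|\theta|\leq2\e$. For every atom $u$,
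\begin{enumerate}
\item $\disp L_u(c')$ is real;
\item the link of $u$ in the support of $c'$ is connected.
\end{enumerate}
\end{proposition}

\begin{proof}
The chain $\tilde z$ is a cycle of $\K_{3\e}$. Its image in $\Sigma$ is the boundary of the image of $c$ modulo $\Gamma$. Let $\mathcal C$ be a compact set of edges with $|\theta|\leq2\e$ which supports $\tilde z$. We enlarge it so that $\Gamma\mathcal C$ contains all the edges with $|\theta|\leq2\e$ for which $p(u,v)$ has height at most $e^D$.

We first move $\tilde z$ into the region where $\Phi$ is positive. For an edge $e\in\mathcal C$ between atoms, let $T_+(e)$ and $T_-(e)$ be the $\mu$-averages of the triangles on $e$, of each of the two types, whose other two coordinates have modulus at most $\e/2$. The sign is that of $e$ in the boundary. The sets of third vertices have $\mu$-measure bounded below. Choose $\delta_n>0$ tending to zero, with $|\tilde z|\leq\delta_n\mu$, and set
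\[b^+=\sum_e\Big(2\delta_n\mu(e)\,T_+(e)+\big(2\delta_n\mu(e)+\tilde z(e)\big)\,T_-(e)\Big).\]
This chain is non-negative. The cycle $\tilde z+\partial b^+$ is negligible and is supported on edges with $|\theta|\leq\e/2$. By Proposition \ref{prop:fill} it equals $\partial b^-$, with $b^-$ negligible in $\K_\e$. Put
\[c'=c+\sum_{\gamma\in\Gamma}\gamma(b^+-b^-).\]
Then $\partial c'=z-\sum\gamma\tilde z=0$. The chain $b^-$ is supported in a fixed compact set, on which $\Phi$ has a positive minimum and which meets finitely many of its translates. So (\ref{eq:close}) gives $|\sum\gamma b^-|\leq c/2$ for large $n$. Hence $c'\geq c/2+\sum\gamma b^+$.

Both $\tilde z-\tilde J$ and $\tilde z-L(b^--b^+)$ are cycles of $\hat\K$. Their difference is a sum of finite cycles in horospheres, which have displacement zero. Summing over $\Gamma$ gives $\disp L_u(c')=\disp(L_u(c)-J_u)$, and (1) follows from Lemma \ref{lem:J}.

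For (2), let $H_1(u)$ be the set of points of $H(u)$ of height $1$. It is the complement of a locally finite family of open discs with disjoint closures, so it is connected. Call an atom $v$ adjacent to $u$ {\it central} if the edge $[u,v]$ has $|\theta|\leq\e/2$ and $p(u,v)$ is within Euclidean distance $2D$ of $H_1(u)$. For large $n$, each point of $H_1(u)$ is within distance $1$ of $p(u,v)$ for some central $v$.

The triples $(u,v,v')$ with $v,v'$ central and $|p(u,v)-p(u,v')|\leq2D+3$ lie in a fixed compact set modulo $\Gamma$. For each triple of this compact set, Lemma \ref{lem:topology}(1) joins $v$ to $v'$ in the link of $u$ in $\K_\e$, and such a path persists under small perturbations. So for large $n$ the paths can be taken to pass through atoms and to use triangles from a fixed compact set of triangles of $\K_\e$. On these triangles $c'\geq c/2>0$. Hence all the central atoms lie in one component of the link.

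Start now from any vertex of the link. Since $c'$ is a non-negative cycle, we can keep turning around $u$ in the positive direction within its support. Each full turn increases $\mathrm{Re}\,s$ by at least $1/2$, so the path leaves every disc. Its steps have length at most $D$. We thus reach an edge $[u,v]$ with $p(u,v)$ within $D$ of $H_1(u)$. This edge is in $\Gamma\mathcal C$, so it lies on a triangle of a translate of $b^+$, whose third vertex is central.
\end{proof}

\section{Surfaces with prescribed slopes}\label{s:gluing}

The equation $\partial c'=0$ is a finite linear system with integer coefficients. Condition (1) of Proposition \ref{prop:cycle} says that the class of $L_u(c')$ in $H_1(T_u;\R)$ lies on a rational line, so it is also defined over $\mathbb Q$. Hence there is a cycle $c''$ with the same support and with positive {\it integer} coefficients which satisfies (1) and (2).

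Take $c''(T)$ abstract ideal triangles for each orbit $\Gamma T$. Their sides are marked by orbits of edges, and their vertices by orbits of atoms. The group $\Gamma$ acts freely on edges and $c''$ is a cycle. So each orbit of edges marks the same number of sides in triangles of the two types. A {\it gluing} of $c''$ is a choice of bijections between these sets of sides. It produces a punctured surface $Z$, possibly disconnected, and taking types gives a finite covering $Z\to S$.

For an arbitrary gluing, we only know that the displacements around all the punctures marked by $\Gamma u$ have a real total. We need this for each puncture separately. We shall use the fact that every even permutation of $m$ letters is a product of two $m$-cycles (see \cite{Bertram}).

\begin{lemma}\label{lem:gluing}
Some positive multiple of $c''$ has a gluing in which the sum of the displacements around each puncture is real.
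\end{lemma}

\begin{proof}
Consider a gluing and an orbit $e$ of edges. The two ends of $e$ have different types, so no puncture lies at both. Let $\sigma:\mathcal A\to\mathcal B$ be the bijection between the sides marked by $e$. Turning around the first end, from a side in $\mathcal B$ to the next side in $\mathcal A$, defines a bijection $\pi:\mathcal B\to\mathcal A$. Turning around the second end defines in the same way $\pi':\mathcal A\to\mathcal B$. Neither depends on $\sigma$. The punctures at the two ends correspond to the cycles of $\pi\sigma$ and of $\sigma^{-1}\pi'$.

Take two copies of the surface. Then $\pi\pi'$ is even, so it is a product of two cycles of full length. We can choose $\sigma$ so that these cycles are $\pi\sigma$ and $\sigma^{-1}\pi'$. With this new gluing, all the punctures at each end of $e$ are merged into one. The other punctures are just duplicated.

Start from any gluing, and perform this operation once for each orbit of edges. Call the {\it content} of a puncture the formal sum of the orbits of its corners. We claim that after $j$ operations the original punctures are divided into blocks, and each current puncture is assigned to a block, in the following way. The content of a current puncture is a positive multiple of the total content of its block, and for each block these multiples add up to $2^j$.

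The claim is clear for $j=0$. At the next step, the punctures at one end of $e$ are exactly those assigned to the blocks whose content involves this end of $e$. So the claim persists if we merge these blocks.

In the end, two original punctures which lie at the same end of some orbit of edges are in the same block. The links are connected, so the punctures marked by $\Gamma u$ form a single block. The sum of the displacements around any final puncture marked by $\Gamma u$ is therefore a positive multiple of $\disp L_u(c'')$.
\end{proof}

\begin{theorem}\label{th:main}
Let $\Delta$ be a quasi-Fuchsian group with cusps, and assign a slope of $M$ to each cusp of $\Delta$. For every $K>1$ there are a subgroup $\Delta'\subset\Delta$ of finite index and a $K$-quasiconformal homeomorphism $f$ of the sphere such that
\begin{enumerate}
\item $f\Delta'f^{-1}\subset\Gamma$;
\item for every parabolic $\gamma\in\Delta'$, the element $f\gamma f^{-1}$ has the slope assigned to the cusp of $\gamma$.
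\end{enumerate}
Moreover, $f$ can be chosen arbitrarily close to the identity.
\end{theorem}

\begin{proof}
Fix a triangle $T_0$ of $\tilde\Sigma$, and let $\e<\e_0/3$. Take $n$ large in Proposition \ref{prop:cycle}. By (\ref{eq:close}), the support of $c'$ contains a triangle $T$ of the same type as $T_0$, whose vertices are within $\e$ of those of the model. Glue as in Lemma \ref{lem:gluing}, and let $Z_0$ be a component containing a triangle marked by $\Gamma T$. Write $Z_0=\tilde\Sigma/\Delta'$, with $\Delta'$ of finite index, in such a way that $T_0$ projects to this triangle.

Send $T_0$ to $T$. Since $\Gamma$ acts freely on edges, there is exactly one way of continuing across each side with a triangle in the orbit prescribed by $Z_0$. We obtain a configuration $(u_a)$ with $\|\theta\|_\infty\leq2\e$. By uniqueness of the continuation, it is equivariant under a homomorphism $\rho:\Delta'\to\Gamma$. Proposition \ref{prop:qc} gives a map $f$ with
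\[f\gamma f^{-1}=\rho(\gamma)\in\Gamma,\qquad K(f)\leq\frac{\e_0+2\e}{\e_0-2\e}.\]
If $\gamma$ generates the stabilizer of a vertex $a$ in $\Delta'$, then $\rho(\gamma)$ translates $H(u_a)$ by plus or minus the sum of the displacements around the corresponding puncture. This number is real and non-zero, so $\rho(\gamma)$ has the assigned slope.

As $\e\to0$, the dilatation of $f$ tends to $1$, and $f$ tends to the identity at the three centres of the model triangle. By compactness of normalized quasiconformal maps, $f$ tends to the identity uniformly.
\end{proof}

\begin{corollary}\label{cor:fuchsian}
Let $\alpha$ be a slope of $M$ and let $K>1$. Then $\Gamma$ contains $K$-quasi-Fuchsian groups with cusps all of whose cusps have slope $\alpha$. Their limit sets approximate every round circle, and they can be modelled on finite covers of any given non-compact hyperbolic surface of finite area.
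\end{corollary}

\begin{proof}
Apply Theorem \ref{th:main} to a Fuchsian group of the given surface which preserves the given circle, and assign $\alpha$ to every cusp.
\end{proof}

\begin{corollary}
For every slope $\alpha$, the Hausdorff dimensions of the limit sets of the quasi-Fuchsian subgroups of $\Gamma$ with cusps, all of slope $\alpha$, are dense in $[1,2]$.
\end{corollary}

\begin{proof}
A $K$-quasiconformal map and its inverse are H\"older with exponent $1/K$, so they change dimensions by a factor at most $K$. In particular, the dimension is continuous on the connected space of quasi-Fuchsian punctured torus groups. It equals $1$ at the Fuchsian groups. By Bishop and Jones \cite{BJ}, it tends to $2$ along a sequence converging to a geometrically infinite group. So it takes every value in $[1,2)$. Subgroups of finite index have the same limit set, and Theorem \ref{th:main} gives the result.
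\end{proof}

\section{Examples and counter-examples}\label{s:examples}

We end with three examples. They concern the constant $K$, the hypothesis on $\Delta$, and the dimension of $M$.

\begin{example}
One cannot take $K=1$, and the index of $\Delta'$ cannot be bounded independently of $K$. Let $\Delta$ be a Fuchsian punctured torus group containing an element $\gamma$ with transcendental trace. Suppose that the index stays at most $m$ along a sequence $K\to1$. Then the traces of the elements $f\gamma^{m!}f^{-1}\in\Gamma$ tend, up to sign, to the trace of $\gamma^{m!}$. The manifold $M$ has finitely many closed geodesics of bounded length, so this limit is attained. This is impossible, because the traces of $\Gamma$ are algebraic.
\end{example}

\begin{example}
The theorem does not extend to all discrete punctured surface groups. Let $\Delta$ be the fibre subgroup of the figure-eight knot group, and let $\Gamma$ be a torsion-free subgroup of finite index in $\mathrm{PSL}_2(\Z[i])$. The limit set of $\Delta'$ is the whole sphere. By Sullivan's rigidity theorem \cite{Sullivan}, a quasiconformal map conjugating $\Delta'$ into $\Gamma$ would be a M\"obius transformation. The traces of $\Delta'$ would then lie in $\Z[e^{2\pi i/3}]\cap\Z[i]=\Z$, so $\Delta'$ would preserve a circle, a contradiction.
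\end{example}

\begin{example}
The freedom to choose the cusps is a three-dimensional phenomenon. Suppose that $\Gamma$ is replaced by a Fuchsian group of finite covolume with two cusps. Any subgroup which is quasiconformally conjugate to $\Delta'$ has finite index, so it has parabolic elements in both cusps. In our proof the third dimension enters in Lemma \ref{lem:clear}, where the limit set of a sheet has measure zero, and in Lemma \ref{lem:circle}, where a horosphere leaves room to go around a disc.
\end{example}

\end{document}
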